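\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\ob}{\bar\omega}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{intro}{Theorem}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\title{Lower bounds for the degrees of points on Fermat curves\\ of prime power exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime, regular or not. We show that Fermat's equation of exponent $p^n$ has no nontrivial solution in any number field of degree less than $cn^2$, where $c>0$ depends only on $p$. In the second case, and without restriction when $p=3$, the range extends to $cp^{n/3}$. The proof is by Chabauty's method at $p$, with annihilating differentials obtained by twisting symbols in $K_2$ along the Fermat tower.
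\end{abstract}

\section{Introduction}

Let $p$ be an odd prime. For a power $N$ of $p$, let $F_N$ be the projective curve with affine equation
\[
x^N+y^N=1.
\]
Its \emph{cusps} are the $3N$ points at which a homogeneous coordinate vanishes. We call an algebraic point \emph{trivial} if it is a cusp or if $x$ and $y$ are both roots of unity. The latter happens exactly when $x^N$ is a primitive sixth root of unity.

Let $K$ be a number field of degree $d$, and let $P=(x,y)$ be a nontrivial point of $F_N(K)$. Write $e(P)$ for the number of embeddings $K\to\bar\Q_p$ under which $x$ and $y$ are both units. For $K=\Q$, the values $e(P)=1$ and $e(P)=0$ are the classical first and second cases.

Our main theorem bounds the exponent in terms of $d$ and $e(P)$, with no other reference to $K$.

\begin{intro}[Theorem \ref{th:main}]
There is a constant $C$, depending only on $p$, such that every nontrivial point $P\in F_{p^n}(K)$ satisfies
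\[
p^n\leq C^{\,1+\sqrt{e(P)}}\,d^3 .
\]
\end{intro}

We always have $e(P)\le d$, and in some situations $e(P)$ is forced to vanish.

\begin{intro}[Examples \ref{ex:all} and \ref{ex:second}]
There is a constant $c>0$, depending only on $p$, such that if $F_{p^n}(K)$ contains a nontrivial point, then
\[
[K:\Q]\geq cn^2 .
\]
If $p=3$, or if no completion of $K$ above $p$ contains $\sqrt{-3}$, then $[K:\Q]\geq cp^{n/3}$.
\end{intro}

\subsection{Motivation and history}

For $N\geq 9$ the line $x+y=1$ meets $F_N$ in nontrivial points of degree at most $N-3$. Debarre and Klassen \cite{DK} deduced from Faltings' theorem on subvarieties of abelian varieties that, for $N\ge7$, the curve $F_N$ has only finitely many points of degree at most $N-2$. The conjecture that bears their names predicts that the nontrivial ones lie on that line. Points of small degree have been determined for a few exponents: see \cite{GR} for primes up to $11$, and \cite{KT,Tz,MT} for $5$, $7$ and $19$. The modular method, as in \cite{FS}, treats large prime exponents over a fixed field satisfying suitable hypotheses.

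The finiteness theorem and Northcott's theorem imply that the least degree of a nontrivial point of $F_{p^n}$ tends to infinity with $n$. That argument gives no rate, since it does not bound the heights of the finitely many points.
\begin{quote}
{\bf Question:} How large can $n$ be, in terms of $d$, if $F_{p^n}$ has a nontrivial point of degree $d$?
\end{quote}
To our knowledge, Theorem \ref{th:main} is the first bound for a general odd prime with a specified dependence on $d$. It falls short of the Debarre--Klassen conjecture. One expects $p^n=O(d)$, whereas our bound is subexponential in general and cubic in the second case. We do not compute $C$, and the theorem says nothing about prime exponents.

We use the method of Chabauty and Coleman \cite{Co} at the bad prime $p$, as McCallum \cite{Mc} did for the second case over $\Q$ when $p$ is regular. We need differentials which annihilate the Mordell--Weil group and whose expansions can be computed. They come from the symbols $\{1-x,1-y\}$ of Ross \cite{Ro}, by the twisting method of Soul\'e \cite{So2} and Kato \cite{Ka}. There is an obstruction to twisting, related to cyclotomic class groups. We control it by reducing cohomology in the Fermat tower to constant coefficients and invoking $\mu=0$, a technique used by Ellenberg \cite{El} to bound Mordell--Weil ranks. It turns out that one difference operator kills the obstruction at every level.

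Throughout, $v$ and $|\cdot|$ are normalized on $\bar\Q_p$ by $v(p)=1$ and $|p|=1/p$. The constants $c_1,c_2,\dots$ are positive integers depending only on $p$.

\section{Twisting symbols in the Fermat tower}

Fix compatible primitive roots of unity $\zeta_{p^i}$. Let $q=p^j$ with $j\ge1$, and put $\zeta=\zeta_q$. For a finite extension $L/\Qp$ and invertible $a,b\in L\otimes\Qp(\zeta)$, let $\langle a,b\rangle\in\Z/q\Z$ be the sum of the Hilbert symbols of order $q$ over the factor fields, written additively by means of $\zeta$.

Let $\Lambda=\Zp[[\Zp^2]]$, with group elements $[w]$ and augmentation ideal $I$. A \emph{difference operator} is a finite product of elements $[w]-1$ with $w\neq0$. Integrals on $F_q$ are defined by the logarithm of its Jacobian. On an open disc they are computed by integrating power series termwise \cite[\S3]{KRZ}.

\begin{prop}\label{pr:lift}
There are a constant $c_1$ and a difference operator $g_0$, independent of $q$, with the following property. Let $\theta=\sum\theta(\alpha,\beta)[\alpha,\beta]$ be a finite integral combination lying in $p^{c_1}g_0\Lambda$, and put
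\[
S(x,y)=\sum\theta(\alpha,\beta)\,\langle 1-\zeta^\alpha x,\,1-\zeta^\beta y\rangle .
\]
Then there is a regular differential $\eta$ on $F_q/\Qp$ such that
\begin{itemize}
\item[(a)] $\int_\Delta\eta=0$ for every $\Q$-rational divisor $\Delta$ of degree zero;
\item[(b)] $\Tr_{L/\Qp}\int_P^{P'}\eta\equiv S(P')-S(P) \pmod q$ for all finite $L/\Qp$ and all non-cuspidal $P,P'\in F_q(L)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $R=\Z[1/p]$, $R_i=R[\zeta_{p^i}]$ and $U=\mathbb P^1_R-\{0,1,\infty\}$. The complement $U_q$ of the cusps in $F_q/R$ is a $\mu_q^2$-torsor over $U$, by $t=x^q$. We use \'etale cohomology. With finite coefficients the groups that occur are finite, so inverse limits are exact.

Let $\LL_q$ be the direct image of $\Zp$ from $U_q$ to $U$, and let $\LL$ be the inverse limit of the $\LL_q$ under trace. Define $\GG$ in the same way from the covers $U\otimes R_i$. It is free of rank one over $\Zp[[\Zp^\times]]$. Let $\gamma$ be a topological generator of $\Zp^\times$. The substitutions $(x,y)\mapsto(\zeta^\alpha x,\zeta^\beta y)$ give an action of $\Lambda$ on $\LL_q\hot\GG$ and on $\LL\hot\GG$. The group $\Zp^\times$ normalizes this action, and acts on $\Zp^2$ through all homotheties.

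The functions $1-x$ and $1-y$ are units on $U_q$. Their cup product is a class $r_q\in H^2(U,\LL_q(2))$. By the projection formula these classes are compatible under trace, and so define $r\in H^2(U,\LL(2))$. The sequence
\begin{equation}\label{eq:seq}
0\to\GG\xrightarrow{\ \gamma-1\ }\GG\to\Zp\to0
\end{equation}
sends $r$ to a $\gamma$-invariant element $o$ of the compact $\Lambda$-module $M=H^3(U,\LL\hot\GG(2))$. We need two lemmas about the annihilator of $o$.

\begin{lem}\label{le:torsion}
The annihilator of $o$ in $\Lambda$ is nonzero.
\end{lem}

\begin{proof}
The ring $R$ has $p$-cohomological dimension $2$, and $U$ is an affine curve over it. So $H^3(U,-)$ is right exact on lisse sheaves, and
\[
H^3(U\otimes R_i,\Zp(k))=H^2(R_i,\Zp(k-1))^2 .
\]
The unique prime of $\Q(\zeta_{p^i})$ above $p$ is principal, so $H^2(R_i,\Zp(1))$ is the $p$-part of the class group. Thus $M/IM$ is the square of the inverse limit of these class groups. This is finitely generated over $\Zp$ by the theorem of Ferrero and Washington \cite{FW}. By Nakayama's lemma, $M$ is finitely generated over $\Lambda$.

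The quotient of $\LL$ by the $k$th step of its augmentation filtration is an iterated extension of sheaves $\Zp(i)$ with $0\le i<k$. The group $H^2(R,\Zp(i+1))$ is zero for $i=0$, and is finite for $i\geq1$ by Soul\'e's theorem \cite{So1}. By right exactness, the finite-dimensional space $(M/I^kM)\otimes\Qp$ has no $\gamma$-coinvariants. It therefore has no $\gamma$-invariants, and $o$ maps to zero in it. This holds for all $k$, so Krull's intersection theorem shows that $o$ vanishes in the localization of $M$ at the prime ideal $I$.
\end{proof}

The second lemma is a form of rigidity for formal tori; compare \cite{Se}.

\begin{lem}\label{le:rigid}
A nonzero ideal of $\Lambda$ stable under $\Zp^\times$ contains the product of a power of $p$ and a difference operator.
\end{lem}

\begin{proof}
The ideal contains a product of its minimal primes. Each such prime $\mathfrak p$ is stable under an open subgroup $H\subset\Zp^\times$. We may suppose $p\notin\mathfrak p$, and must find $w\ne0$ with $[w]-1\in\mathfrak p$. Regard the zero locus $V$ of $\mathfrak p$ as a rigid space of characters $(\chi_1,\chi_2)$ of $\Zp^2$. If $V$ is finite, its points have finite order and the claim is clear.

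Otherwise $\mathfrak p$ is principal. Its generator is divisible modulo $p$ by $[w]-1$ for only finitely many directions $w$. After a change of basis, Weierstrass preparation therefore makes $V$ finite and surjective over the open $\chi_1$-disc. Choose a point of $V$ with $\log\chi_1\ne0$, and write $\log\chi_2=\kappa\log\chi_1$ there. This relation holds on the $H$-orbit of the point, an infinite subset of an affinoid. After a finite extension of scalars it thus holds on an irreducible component $V_0$ of $V$, again finite and surjective over the disc.

At the finitely many points of $V_0$ above $\chi_1=1$, the values of $\chi_2$ are killed by some $p^k$. Hence $\chi_2^{p^k}=\exp(p^k\kappa\log\chi_1)$ on the part of $V_0$ above a neighborhood of $1$. By analytic continuation, $\chi_2^{p^k}$ equals its normalized trace to the disc on all of $V_0$. That trace is a bounded analytic function which is multiplicative near $1$, and so everywhere. It is an endomorphism of the formal multiplicative group, and hence is $\chi_1^{s}$ for some $s\in\Zp$. So $[-s,p^k]-1$ vanishes on $V_0$ and lies in $\mathfrak p$.
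\end{proof}

The annihilator of $o$ is stable under $\Zp^\times$, so it contains some $p^{c_1}g_1$ with $g_1$ a difference operator. Let $\theta_1\in p^{c_1}g_1\Lambda$.

Consider the analogue of \eqref{eq:seq} with $\gamma$ replaced by $\gamma^{(p-1)p^{j-1}}$. After tensoring with $\LL_q(2)$ it is $\Lambda$-linear, because this power of $\gamma$ fixes $\zeta$. It gives an exact sequence
\[
H^2(U,\LL_q\hot\GG(2))\to H^2(U_q\otimes R_j,\Zp(2))\xrightarrow{\ \partial\ }H^3(U,\LL_q\hot\GG(2)).
\]
There is a map from \eqref{eq:seq} to its analogue which is the identity on the first term and induces restriction on the last. So $\partial r_q$ is the image of $o$, and $\partial(\theta_1r_q)=0$. In other words, $\theta_1r_q$ is a universal norm from the rings $R_i$.

Twist a norm-compatible family above it by $(\zeta_{p^i})_i^{\otimes-1}$. We obtain $\xi_1\in H^2(U_q\otimes R_j,\Zp(1))$ with
\[
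\xi_1\equiv\theta_1r_q\otimes\zeta^{\otimes-1}\pmod q .
\]
Over $R_j$ the cusps are disjoint sections, each fixed by one of $[1,0]$, $[0,1]$, $[1,1]$. So
\[
g_2=([1,0]-1)([0,1]-1)([1,1]-1)
\]
kills all residues, and $g_2\xi_1$ extends to a class $\xi\in H^2(F_q\otimes R_j,\Zp(1))$. Put $g_0=g_1g_2$, and write $\theta=\theta_1g_2$.

Corestrict $\xi$ to $F_q/R$. Evaluating it and taking local invariants defines a homomorphism $\mathrm{Pic}(F_q/\Qp)\to\Zp$. The degree zero part of this group is the product of a finite group and a finitely generated free $\Zp$-module. On it, the homomorphism is therefore integration of a regular differential $\eta$. After changing the sign of $\eta$ if necessary, (b) holds. A closed point of $F_q/\Q$ extends over $R$, so its invariants away from $p$ vanish. Global reciprocity now gives (a).
\end{proof}

\section{Differentials near the trivial points}

Assume $j\geq6$. Fix an integer $m$ with $1\le m\le j-2$, and an integer $E\geq2$, prime to $p$, with $q/E\geq 2j+3$. Put
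\[
\Omega=\{(\alpha,\beta)\in\Zp^2: v(\alpha)=0,\ v(\beta)=m\},\qquad f(T)=\frac{T}{1-T}.
\]
Write $\Tr$ for the sum over the conjugates of $\zeta$, all other quantities being held fixed. Then
\begin{equation}\label{eq:trace}
q^{-1}\Tr\zeta^k=1_{q\mid k}-p^{-1}1_{(q/p)\mid k}.
\end{equation}

We attach to each $(\alpha,\beta)\in\Omega$ a differential $\phi_{\alpha,\beta}$ on certain discs in $F_q$. Each disc has a parameter $u$, which ranges over $v(u)\ge 1/E$, and each is contained in a larger open disc. There are three \emph{cuspidal discs}:
\begin{align*}
D_x&:\ x=u,\ \ y=(1-u^q)^{1/q}, & \phi_{\alpha,\beta}&=\beta q^{-1}\Tr\bigl(f(\zeta^\alpha u)f(\zeta^\beta)\bigr)\,du/u,\\
D_y&:\ y=u,\ \ x=(1-u^q)^{1/q}, & \phi_{\alpha,\beta}&=-\alpha q^{-1}\Tr\bigl(f(\zeta^\alpha)f(\zeta^\beta u)\bigr)\,du/u,\\
D_\infty&:\ x=1/u,\ \ y=-x(1-u^q)^{1/q}, & \phi_{\alpha,\beta}&=(\alpha-\beta)q^{-1}\Tr\bigl(f(\zeta^{-\alpha}u)f(-\zeta^{-\beta}u)\bigr)\,du/u.
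\end{align*}
For $p\geq5$ there are two more. Let $\omega$ be a primitive sixth root of unity, let $\ob=\omega^{-1}$, and let $\varpi^{p-1}=p$. The disc $D_\omega$ is given by
\[
x=\omega e^X,\quad y=\ob e^Y,\quad Y=\varpi u,\quad X=q^{-1}\log\bigl(1+\lambda(e^{qY}-1)\bigr),\quad \lambda=\omega^q .
\]
Here $x$ and $y$ are power series in $u$ with integral coefficients, and $X\equiv\lambda Y\pmod q$. Exchanging $\omega$ and $\ob$ gives $D_{\ob}$. On these two discs we put
\[
\phi_{\alpha,\beta}=q^{-1}\Tr\bigl(f(\zeta^\alpha x)f(\zeta^\beta y)\bigr)(\beta\,dX-\alpha\,dY).
\]
Let $\|W\,du\|$ be the supremum of $|W|$ on the disc in question. In every case
\begin{equation}\label{eq:homog}
\|\phi_{\alpha,\beta}\|\le p^2,\qquad \phi_{a\alpha,a\beta}=a\,\phi_{\alpha,\beta}\quad(a\in\Zp^\times).
\end{equation}
Finally, write
\[
g_0\cdot([1,0]-1)^2([0,1]-1)^2=\sum_{w\in\Sigma}n_w[w],\qquad n_w\neq0 .
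\]
The finite set $\Sigma$ depends only on $p$. Replacing each $[w]$ by $[p^{m+1}w]$ gives a multiple of this operator in $\Lambda$.

\begin{prop}\label{pr:approx}
For each $z\in\Omega$ there is a regular differential $\eta$ on $F_q/\Qp$, satisfying (a) of Proposition \ref{pr:lift}, such that on each disc
\[
\Bigl\|\eta-p^{c_1}\sum_{w\in\Sigma}n_w\,\phi_{z+p^{m+1}w}\Bigr\|\le p^{4-j/2}.
\]
\end{prop}

\begin{proof}
We start with an explicit reciprocity law. Put $\delta=T\,d/dT$.

\begin{lem}\label{le:recip}
Let $L/\Qp$ be tamely ramified, let $a\in1+p^3(\OO_L\otimes\Zp[\zeta])$, and let $B\in\OO_L[[T-1]]^\times$. With a sign depending only on conventions,
\[
\langle a,B(\zeta)\rangle\equiv\pm\Tr_{L/\Qp}\Bigl(q^{-1}\Tr\bigl(\log a\cdot(\delta\log B)(\zeta)\bigr)\Bigr)\pmod q .
\]
\end{lem}

\begin{proof}
Work in a factor field $L'$. By a theorem of Kurihara \cite{Ku}, there is a homomorphism from $\Omega^1_{\OO_{L'}/\Zp}$ to the $p$-adic completion of $K_2(L')$ which sends $b\,db'/b'$ to $\{\exp(p^2b),b'\}$, for $b$ integral and $b'$ a unit. Since $L$ is tame, $p$ kills $\Omega^1_{\OO_L/\Zp}$. Hence $p\,d\log B(\zeta)=p\,(\delta\log B)(\zeta)\,d\log\zeta$, and
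\[
\langle a,B(\zeta)\rangle=\bigl\langle\exp\bigl(\log a\cdot(\delta\log B)(\zeta)\bigr),\zeta\bigr\rangle .
\]
Now use the Artin--Hasse formula $\langle a',\zeta\rangle=\pm q^{-1}\Tr_{L'/\Qp}\log a'$.
\end{proof}

Apply Proposition \ref{pr:lift} to $\theta=p^{c_1}\sum n_w[z+p^{m+1}w]$, which is supported on $\Omega$. Summation against $\theta$ kills every function of $\alpha$ alone or of $\beta$ alone, and also the product of such a function with $\beta-\alpha$. We claim that on each disc, at non-cuspidal points, the symbol $\langle1-\zeta^\alpha x,1-\zeta^\beta y\rangle$ in $S$ can be replaced by $\langle A(\zeta,u),B(\zeta,u)\rangle$, where $A$ and $B$ are invertible integral power series in $T-1$ and $u$.

On $D_\omega$ and $D_{\ob}$, take $A=1-T^\alpha x$ and $B=1-T^\beta y$. On the cuspidal discs, $(1-u^q)^{1/q}\equiv1\pmod{p^{j+3}}$. Replacing this quantity by $1$ changes the entries of the symbol by $q$th powers. Discarding terms killed by $\theta$, we may then take
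\[
A=1-T^\alpha u,\quad B=\frac{1-T^\beta}{1-T^{p^m}}\quad\text{on }D_x,\qquad
A=\frac{1-T^\alpha}{1-T},\quad B=1-T^\beta u\quad\text{on }D_y .
\]
On $D_\infty$, take $A=1-T^{-\alpha}u$ and $B=1+T^{-\beta}u$. The Steinberg relation gives
\[
\langle-\zeta^\alpha xA,\ \zeta^\beta xB\rangle=\langle A,B\rangle+(\beta-\alpha)\bigl(\langle x,\zeta\rangle+\langle A,\zeta\rangle+\langle B,\zeta\rangle\bigr),
\]
and $\theta$ kills the last three terms. This proves the claim. In each case, direct differentiation shows that
\[
q^{-1}\Tr\bigl(\partial_u\log A\cdot\delta\log B-\partial_u\log B\cdot\delta\log A\bigr)\,du,
\]
evaluated at $T=\zeta$, is $\phi_{\alpha,\beta}$ up to terms killed by $\theta$.

Choose the sign of $\eta$ to match Lemma \ref{le:recip}, and let $W\,du$ be the difference to be estimated. There are a tamely ramified field $L$, over which the disc is defined, and $u\in L$ with $v(u)=1/E$ and $|W(u)|=\|W\|$. Put $k=\lfloor j/2\rfloor$ and let $t\in p^k\OO_L$. At $T=\zeta$ we have
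\[
\langle A(u+t),B(u+t)\rangle-\langle A(u),B(u)\rangle
=\Bigl\langle\frac{A(u+t)}{A(u)},B(u+t)\Bigr\rangle-\Bigl\langle\frac{B(u+t)}{B(u)},A(u)\Bigr\rangle .
\]
Evaluate the right side by Lemma \ref{le:recip}, and expand both sides of (b) to first order in $t$. Since $\|\eta\|\le\max(\|W\|,p)$, we find
\[
|\Tr_{L/\Qp}(tW(u))|\le\max\bigl(p^{-j},\ p^{2-2k},\ p^{1-2k}\|W\|\bigr).
\]
As $L$ is tame, $\Tr_{L/\Qp}\OO_L=\Zp$. So for some $t$ the left side is at least $p^{-k-1}\|W\|$. It follows that $\|W\|\le p^{3-k}$.
\end{proof}

Now let $\Delta=\sum(P_i-Q_i)$ be a $\Q$-rational divisor, where $Q_i$ is the center of one of the discs and $P_i$ lies in that disc, with parameter $u_i$ satisfying $v(u_i)\geq3$. For each disc $D$ put
\[
\|\Delta\|_D=\max_{k\geq1}\ p^{k/E}\Bigl|\frac1k\sum_{P_i\in D}u_i^k\Bigr|,
\]
and let $\|\Delta\|$ be the largest of these numbers. The integral of a differential $\phi$ over the part of $\Delta$ in $D$ has absolute value at most $\|\phi\|\,\|\Delta\|_D$. Define
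\[
\Psi(\alpha,\beta)=\sum_i\int_{Q_i}^{P_i}\phi_{\alpha,\beta}.
\]
The next proposition removes the unknown operator $g_0$.

\begin{prop}\label{pr:constant}
There is a constant $c_2$ with the following property. Let $m\ge c_2$, and let $\kappa$ be an integer with $1\le\kappa\le j/2-c_2$. If $v(s)=m$ and $s'\equiv s\pmod{p^{2\kappa+4m+c_2}}$, then
\[
|\Psi(1,s)-\Psi(1,s')|\le p^{2-\kappa}\|\Delta\| .
\]
\end{prop}

\begin{proof}
Regard $\Psi$ as taking values in the ball of radius $p^2\|\Delta\|$ modulo the ball of radius $p^{2-\kappa}\|\Delta\|$. This group is killed by $p^\kappa$. By Proposition \ref{pr:approx},
\begin{equation}\label{eq:web}
\sum_{w\in\Sigma}n_w\Psi(z+p^{m+1}w)=0\qquad(z\in\Omega).
\end{equation}
Let $\ell>m$ be minimal such that $\Psi$ is invariant under translation by $p^\ell\Zp^2$. Such an $\ell$ exists, since $\ell=j$ has this property. Put $k=\max(\lceil\ell/2\rceil,\kappa,m+1)$.

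Fix $z\in\Omega$, and put $z_w=z+p^{m+1}w$ and $\Psi_w(t)=\Psi(z_w+t)$ for $t\in p^k\Zp^2$. For $a\in p^k\Zp$ we have
\[
z_w+t+az_w\equiv(1+a)(z_w+t)\pmod{p^\ell}.
\]
So by \eqref{eq:homog}, $\Psi_w$ is invariant under translation by $p^k\Zp z_w$.

Choose $c_3$ larger than the valuations of all nonzero coordinates of differences of elements of $\Sigma$, and assume $m\geq c_3$. Since $z_w\in\Omega$, we have $v(\det(z_w,z_{w'}))\le 2m+c_3$ for $w\neq w'$. The group $\Zp^2$ can be totally ordered, and the largest element $w_0$ of $\Sigma$ has $n_{w_0}=\pm1$.

The function $\Psi_{w_0}(t)$ depends only on $\det(z_{w_0},t)$. Let $\mathsf T$ be the shift of this variable by $p^{k+2m+c_3}$. For each $w\ne w_0$, some translation in $p^k\Zp z_w$ acts on $\Psi_{w_0}$ as $\mathsf T$. Applying the corresponding differences to \eqref{eq:web} gives
\[
(\mathsf T-1)^{\#\Sigma}\,\Psi_{w_0}=0.
\]
By the binomial theorem, the $p^{\kappa+\#\Sigma}$-th power of $\mathsf T$ fixes $\Psi_{w_0}$. As $z$ was arbitrary,
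\[
\ell\le k+2m+c_3+\kappa+\#\Sigma .
\]
Hence $\ell\le2\kappa+4m+c_2$ for suitable $c_2$.
\end{proof}

\section{Points of small degree}

\begin{thm}\label{th:main}
Let $p$ be an odd prime. There is a constant $C$, depending only on $p$, such that for every number field $K$ of degree $d$ and every nontrivial $P\in F_{p^n}(K)$,
\[
p^n\le C^{\,1+\sqrt{e(P)}}\,d^3 .
\]
\end{thm}

We will construct from $P$ a divisor for which $\Psi$ violates Proposition \ref{pr:constant}. Two lemmas are needed.

\begin{lem}\label{le:sums}
Let $(z_i)$ be a nonempty family of at most $D$ nonzero elements of $\bar\Q_p$ with $v(z_i)\geq3$. Let $b_k$ be either of the sequences $\sum_i z_i^k/k$ or $\sum_i z_i^k/k!$, and put $R=\max_{k\ge1}|b_k|$. Then $R>0$, and $|b_k|\le p^{1-k}R$ for $k>2D$.
\end{lem}

\begin{proof}
Let $V=\min v(z_i)$. Suppose that $v(\sum z_i^k/k)>kV+1$ for all $k\le D$. Exponentiating, the coefficient of $T^k$ in $\prod(1-z_iT)$ has valuation greater than $kV$ for every $k\ge1$. This contradicts the Newton polygon. So $R\ge p^{-DV-1}$. For $k>2D$ we have $v(b_k)\geq kV-k/2\geq DV+k$.
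\end{proof}

\begin{lem}\label{le:bernoulli}
Let $p\ge5$. There is a constant $c_4$ such that for every nontrivial primitive character $\chi$ of $p$-power conductor $q'$, and either choice of $\omega$,
\[
\Bigl|\sum_{a=1}^{q'}\chi(a)\omega^a\Bigr|\geq p^{-c_4}.
\]
\end{lem}

\begin{proof}
Up to the unit $1-\omega^{q'}$, the sum is $\int_{\Zp^\times}\chi\,d\mu$ for the bounded measure
\[
\mu(a+p^i\Zp)=\omega^a/(1-\omega^{p^i})\qquad(0\le a<p^i).
\]
As a complex number, this integral is the value at $s=0$ of $\sum\chi(a)\omega^aa^{-s}$. Separating the real and imaginary parts of $\omega^a$, that value is
\[
\tfrac12(1-2\chi(2))(1-3\chi(3))L(0,\chi)\qquad\text{or}\qquad\pm\tfrac{\sqrt{-3}}2(1+2\chi(2))L(0,\chi\chi_{-3}),
\]
according as $\chi$ is odd or even. Here $\chi_{-3}$ is the quadratic character modulo $3$. Neither value is zero. So the $p-1$ Iwasawa power series attached to $\mu$ are nonzero and do not vanish at any such $\chi$. Weierstrass preparation now bounds the valuations.
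\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $P=(x_0,y_0)$ and $e=e(P)$. Put
\[
\tau=\lceil 12\sqrt e+\log_p(6e+1)\rceil+3,\qquad m_0=\tau+c_2+c_4+4,\qquad r_0=\lceil\log_pd\rceil+2,
\]
with $c_4=1$ if $p=3$. Let $r$ be an integer with $r_0\le r\le r_0+\sqrt e$, to be chosen below, and let $j=n-r$ and $q=p^j$. Suppose the theorem fails for a very large $C$. Since $m_0=O(1+\sqrt e)$, we may then assume
\begin{equation}\label{eq:large}
j\geq2\log_pd+C'm_0
\end{equation}
for any prescribed $C'=C'(p)$. Let $E\in\{6d,6d+1\}$ be prime to $p$. For $C'$ large, the hypotheses on $j$, $E$, $m$ and $\kappa$ in \S3 hold for all the choices made below.

\medskip
\emph{The divisor.} The point $(x,y)=(x_0^{p^r},y_0^{p^r})$ lies on $F_q$. A completion of $K$ above $p$ has ramification index at most $d$. So the $p^r$th power of an element of positive valuation has valuation at least $3$, and the $p^r$th power of a unit is congruent modulo $p^3$ to a root of unity of order prime to $p$.

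If $x$ and $y$ are not both units under a given embedding, it follows that $(x,y)$ lies in a cuspidal disc, with $v(u)\geq3$. If they are both units, then $x^q$ and $y^q$ are congruent modulo $q$ to roots of unity $\xi,\xi'$ of order prime to $p$. By a theorem of Tate and Voloch \cite{TV}, $|\xi+\xi'-1|$ is either zero or bounded below in terms of $p$. By \eqref{eq:large} it is zero, so $\{\xi,\xi'\}=\{\omega,\ob\}$. In this case $p\geq5$, the completion contains $\omega$, and $(x,y)$ lies in $D_\omega$ or $D_{\ob}$ with $v(Y)\geq 3$. Increasing $r_0$ by one, we also have $v(u)\ge3$ there.

The group $S_3$ acts on $F_q$ over $\Q$, its involutions being
\[
(x,y)\mapsto(y,x),\qquad(1/x,-y/x),\qquad(-x/y,1/y).
\]
Let $P_i$ run over the $6d$ images of $(x,y)$ under embeddings and under $S_3$, and let $Q_i$ be the corresponding centers. The group is transitive on the three cuspidal centers and on the other two. So $\sum Q_i$ is $\Q$-rational, and hence so is $\Delta=\sum(P_i-Q_i)$. No parameter $u_i$ is zero, because $P$ is nontrivial.

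The three cuspidal discs carry the same family of at most $2d$ parameters $u_i$. Put
\[
b_a=\frac1a\sum u_i^a\in\Qp,\qquad R_c=\max_{a\geq1}|b_a| .
\]
The disc $D_\omega$ carries $3e$ points, with coordinates $Y_i$, and the points of $D_{\ob}$ have coordinates $-Y_i$. Put
\[
h(b)=\sum_i(\exp(bY_i)-1)=\sum_{k\geq1}h_kb^k\in\Qp(\omega)[[b]],\qquad R_\omega=\max|h_k| .
\]
By Lemma \ref{le:sums}, $R_c$ and $R_\omega$ are not both zero. The same lemma and the inequality $|(k-1)!\,\varpi^{-k}|\le p^2k$ give
\begin{equation}\label{eq:norms}
\|\Delta\|_D\le pR_c\ \text{ on cuspidal discs},\qquad\|\Delta\|_D\le p^\tau R_\omega\ \text{ on }D_\omega\text{ and }D_{\ob}.
\end{equation}

\medskip
\emph{The choice of $r$.} If $e=0$, take $r=r_0$. Suppose $e>0$. By Lemma \ref{le:sums}, the largest coefficient of $h'$ has absolute value at least $R_\omega/6e$, and $h'$ has fewer than $6e$ zeros in the closed unit disc. Increasing $r$ by one replaces $h(b)$ by $h(\pm pb)$. We can therefore choose $r$ so that $h'$ has $k\le6\sqrt e$ zeros of absolute value $1$.

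Let $H$ be the monic polynomial with these zeros. The $k$th finite difference of $t\mapsto H(1+pt)$ is $p^kk!$, so $|H(b)|\ge p^{-2k}$ for some $b\in1+p\Zp$. By Weierstrass preparation,
\begin{equation}\label{eq:lower}
\max_{b\in\Zp^\times}|h'(b)|\geq p^{-\tau}R_\omega .
\end{equation}

\medskip
\emph{Case 1: $R_c>p^{-2m_0}R_\omega$.} Take $m=3m_0$, $\kappa=m+2$ and $\ell=2\kappa+4m+c_2$. By \eqref{eq:norms}, $\|\Delta\|\le p^{m-2}R_c$. So Proposition \ref{pr:constant} gives
\begin{equation}\label{eq:case1}
|\Psi(1,s)-\Psi(1,s')|\le R_c\qquad\text{if }s\equiv s'\equiv p^m\pmod{p^\ell}.
\end{equation}
We compute the contribution of each disc to $\Psi(1,s)$, ignoring terms independent of $s$ and terms of absolute value at most $R_c$. The contribution of $D_x$ is at most $p^{2-m}R_c$, and can be ignored.

Next consider $D_\omega$ and $D_{\ob}$. Write $s=p^ms_1$, $q'=q/p^m$, $\zeta'=\zeta^{p^m}$ and $\omega'=\omega^{p^m}$, and let $\Tr'$ be the sum over the conjugates of $\zeta'$. The sum of $f(\zeta x)$ over the $\zeta$ above a given $\zeta'$ is $p^mf(\zeta'x^{p^m})$. So on $D_\omega$,
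\[
\phi_{1,s}\equiv-q'^{-1}\Tr'(f_1f_2)\,dY\pmod{p^{m-1}},\qquad f_1=f(\zeta'\omega'),\quad f_2=f(\zeta'^{s_1}\ob e^Y).
\]
On $D_{\ob}$, replace $Y$ by $-Y$ and $\zeta'$ by its inverse, and use $f(1/T)=-1-f(T)$. The result is $q'^{-1}\Tr'((1+f_1)(1+f_2))\,dY$. The sum of the two is $q'^{-1}\Tr'(1+f_1+f_2)\,dY$, which is independent of $s$. So these two discs can also be ignored.

By \eqref{eq:trace}, $q^{-1}\Tr(f(\zeta)\zeta^k)$ equals $p^{-1}\lfloor pk/q\rfloor$ plus a constant, for $0\le k<q$. What remains of $\Psi(1,s)$ is therefore
\begin{equation}\label{eq:cusps}
-\frac1p\sum_{a\geq1}b_a\Bigl\lfloor p\Bigl\{\frac{sa}q\Bigr\}\Bigr\rfloor
+(1-s)\sum_{a,a'\geq1}(-1)^{a'}\,b_{a+a'}\;q^{-1}\Tr\zeta^{-a-sa'},
\end{equation}
where braces denote the fractional part.

Put $A=4d$, and let $a_0\le A$ be the largest index with $|b_{a_0}|=R_c$. In the first sum only the terms with $a\le a_0$ matter. By Lemma \ref{le:sums}, in the second sum only the terms with $a+a'\le A$ matter. Choose integers $s_\pm\equiv p^m\pmod{p^\ell}$ of the form
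\[
s_\pm=\frac q{pa_0}\pm\epsilon_\pm,\qquad \frac A{a_0}<\epsilon_\pm\le\frac A{a_0}+p^\ell .
\]
By \eqref{eq:large} we have $q>3p^{\ell+1}A^2$, and hence $A+A\epsilon_\pm<q/(pa_0)$.

Suppose $q/p$ divides $a+s_\pm a'$, with $a+a'\le A$. The last inequality forces $a\pm\epsilon_\pm a'=0$ and $a_0\mid a'$. This is impossible, since then $\epsilon_\pm a'>A$. So the relevant terms of the second sum in \eqref{eq:cusps} vanish at $s_\pm$.

The same inequality shows that, for $a\le a_0$, the integer $\lfloor p\{s_\pm a/q\}\rfloor$ is zero, except that it is $1$ for $s_+$ and $a=a_0$. Hence
\[
|\Psi(1,s_+)-\Psi(1,s_-)|=pR_c,
\]
contradicting \eqref{eq:case1}.

\medskip
\emph{Case 2: $R_c\le p^{-2m_0}R_\omega$.} Here $e>0$ and $p\ge5$. Take $m=m_0$ and $\kappa=2m+\tau+2$, and keep the notation $q'$, $\omega'$, $s_1$ from Case 1. The cuspidal discs contribute at most $p^{3-2m}R_\omega$ to $\Psi$. We compute $\Psi(1,s)$ up to errors of this size and up to functions of $s$ modulo $q/p$.

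On $D_\omega$, expand
\[
f(\zeta x)f(\zeta^sy)=\frac1{(1-x^q)(1-y^q)}\sum_{a,b=1}^q\zeta^{a+sb}x^ay^b .
\]
The denominator is congruent to $1$ modulo $q$. By \eqref{eq:trace}, only the terms with $p\nmid b$ and $a\equiv-sb\pmod q$ need be kept. For such a term,
\[
x^ay^b(s\,dX-dY)\equiv-\omega^{a-b}\,b^{-1}\,d\exp\bigl(b(1-s\lambda)Y\bigr)\pmod q .
\]
So $D_\omega$ contributes $-\sum\omega^{a-b}\,h(b(1-s\lambda))/b$.

For $D_{\ob}$ we replace $\omega$, $\lambda$, $Y_i$ by $\ob$, $\lambda^{-1}$, $-Y_i$. After the substitution $(a,b)\mapsto(q-a,q-b)$, its contribution is $\sum\omega^{a-b}\,h(b(1-s\lambda^{-1}))/b$. By Taylor's formula, the total is
\[
s(\lambda-\lambda^{-1})\,\Phi(s),\qquad\Phi(s)=\sum_{0<b<q,\ p\nmid b}\omega^{a-b}h'(b),
\]
where $a$ is the least positive residue of $-sb$ modulo $q$. The factor $\lambda-\lambda^{-1}=\pm\sqrt{-3}$ is a unit. Proposition \ref{pr:constant} thus gives
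\[
|\Phi(s+q/p)-\Phi(s)|\le p^{3-m}R_\omega\qquad(v(s)=m).
\]

Let $\chi$ be a primitive character modulo $q'$. The same bound then holds for
\[
\sum_{s_1\bmod q'}\chi(s_1)\Phi(p^ms_1)=\chi(-1)\Bigl(\sum_{a=1}^{q'}\chi(a)\omega'^a\Bigr)\Bigl(\sum_{0<b<q}\bar\chi(b)\,\ob^bh'(b)\Bigr).
\]
Apply Lemma \ref{le:bernoulli} to the first factor. In the second, collect the terms in each class modulo $q'$. This produces the unit $(1-\ob^q)/(1-\ob^{q'})$ and an error of at most $|q'|R_\omega$. We obtain
\begin{equation}\label{eq:chars}
\Bigl|\sum_{0<b<q'}\bar\chi(b)\,\ob^bh'(b)\Bigr|\le p^{3+c_4-m}R_\omega\qquad\text{for all primitive }\chi\bmod q'.
\end{equation}

The numbers $\ob^bh'(b)$ lie in the unramified field $\Qp(\omega)$. Over this field, a $p$-power cyclotomic polynomial is irreducible and a root generates the ring of integers. After decomposing according to the characters of $\mu_{p-1}$, the inequality \eqref{eq:chars} therefore says that $b\mapsto\ob^bh'(b)$ is constant on unit classes modulo $q'/p$, up to $p^{3+c_4-m}R_\omega$.

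Compare $b$ with $b+q'/p$, for $0<b<q'/p$. The two values of $h'$ differ by at most $|q'/p|R_\omega$, while $1-\ob^{q'/p}$ is a unit. Hence $|h'(b)|\le p^{3+c_4-m}R_\omega$ for all $b\in\Zp^\times$. Since $m>\tau+c_4+3$, this contradicts \eqref{eq:lower}.
\end{proof}

We end with the two consequences stated in the introduction.

\begin{exmp}\label{ex:all}
Let $K$ be any number field of degree $d$. Since $e(P)\le d$, Theorem \ref{th:main} gives
\[
n\log p\le(1+\sqrt d)\log C+3\log d .
\]
So every point of $F_{p^n}$ of degree less than $cn^2$ is trivial, for some $c=c(p)>0$.
\end{exmp}

\begin{exmp}\label{ex:second}
Suppose that $p=3$, or that no completion of $K$ above $p$ contains $\sqrt{-3}$. The second condition holds, for instance, if $p\equiv2\pmod3$ and $K/\Q$ is Galois of odd degree. The use of the Tate--Voloch theorem in the proof above shows that $e(P)=0$ once $p^n/d$ is large in terms of $p$. So a nontrivial point of $F_{p^n}(K)$ forces $p^n=O(d^3)$, with an implied constant depending only on $p$.
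\end{exmp}

\end{document}
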